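\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\re{\mathop{\rm Re}\nolimits}
\def\im{\mathop{\rm Im}\nolimits}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\Hel{H_{\rm el}}
\def\Hat{H_{\rm at}}

\numberwithin{equation}{section}

\begin{document}

\title[Molecules at the dissociation threshold]{On the Born-Oppenheimer approximation at the dissociation threshold, and the Efimov effect for Coulomb molecules}
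\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reduce the full Coulomb Hamiltonian of a neutral diatomic molecule to a scalar operator, with a remainder that stays negligible at the dissociation threshold. For an electronic curve of the usual shape, this gives the positions and widths of the resonances at distance of order $h^3$ from the threshold, where $h^2$ is the electronic to nuclear mass ratio. It also proves the Gribakin-Flambaum formula for the scattering length of two atoms, and the existence of threshold resonances for a sequence of nuclear masses. We then show, without any spectral assumption, that the Efimov effect occurs for purely Coulomb forces: for suitable masses, three hydrogen-like atoms, no two of which bind, have infinitely many bound states.
\end{abstract}

\maketitle

\section{Introduction}

We study molecules with Coulomb interactions at the energy where they break up into neutral atoms.

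Let $h^2$ be the ratio of the electronic mass to the reduced nuclear mass. Since \cite{BoOp}, the nuclei are described for small $h$ by an operator $-h^2\Delta+\lambda(x)$, where $\lambda$ is an electronic level. This was justified for bound states in \cite{CDS, Ha, KMSW}, for the time evolution in \cite{MaSo1}, and for scattering at energies above the threshold in \cite{KMW, JKW}; see \cite{Je} for a review. For resonances with Coulomb forces, a reduction was obtained by Martinez and Messirdi \cite{MaMe} after a modification of the Hamiltonian near the collisions of the nuclei, and by Martinez and Sordoni \cite{MaSo2} without it. Widths have been computed for reduced models, for instance in \cite{HeSj, GrMa}.

These results do not resolve the spectrum at the dissociation threshold. The electronic level tends to its limit like $-C_6|x|^{-6}$, so that the relevant length and energy are
\begin{equation}\label{scales}
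\beta:=(C_6/h^2)^{1/4},\qquad \eps_h:=h^2\beta^{-2}=C_6^{-1/2}h^3 .
\end{equation}
The remainder in the known reductions is $\cO(h^2)$ at best. This is not a defect of the proofs: the non-adiabatic couplings do not decay at infinity, and they move the threshold by much more than $\eps_h$. Moreover, the nuclear motion is no longer semiclassical at distance $\beta$. Yet this is the regime of ultracold collisions, where physicists use the scalar model and deduce universal laws from it \cite{GrFl, Ga}. For fixed masses, the possible behaviours of a Coulomb Hamiltonian at such a threshold are analysed by Skibsted and Wang \cite{SkWa}. Our purpose is to find what happens as the masses vary.

We construct an exact scalar reduction whose remainder, outside the classically forbidden region, is $\cO(h^2)$ \emph{relative to} $-h^2\Delta+|x|^{-6}$. Let $V$ be the lowest electronic level minus its limit, $r_0$ its zero, and
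\begin{equation}\label{action}
S:=\int_{r_0}^\infty\sqrt{-V(r)}\,dr .
\end{equation}
Under assumptions (A1)--(A3) below, we prove that the eigenvalues and resonances of the molecule, measured from the exact threshold in units of $\eps_h$, are asymptotic to the zeros of a universal function that depends on the molecule only through $S/h$ modulo $\pi$ (Theorem \ref{thres}). We also prove that the scattering length of the two atoms is
\begin{equation}\label{GF}
a(h)=\frac{2\pi}{\Gamma(1/4)^2}\Big(\frac{C_6}{h^2}\Big)^{1/4}\Big(1-\tan\Big(\frac Sh-\frac\pi8+\cO(h|\ln h|)\Big)\Big)
\end{equation}
(Theorem \ref{thGF}). This formula was found for the scalar model, by a WKB argument, by Gribakin and Flambaum \cite{GrFl}. It shows that the molecule has a threshold resonance for infinitely many values of the nuclear mass.

For three particles with short-range forces, threshold resonances in two of the pairs produce infinitely many bound states. This is the Efimov effect \cite{Ef}, proved in \cite{Ya, OvSi, Ta, So}. The case of three clusters with short-range forces is studied in \cite{Wa} (see also \cite{Gr2}). In these works the resonances are assumed, or are obtained by adjusting the potentials. With unit Coulomb charges there is no potential to adjust, and one has to control all the ways in which the charges can rearrange. To our knowledge, no Coulomb Hamiltonian was known to have the Efimov effect. We prove that there are such Hamiltonians, with five and with six particles (Theorem \ref{thEf}). In particular, a molecule whose lowest break-up is into neutral spherical atoms can have an infinite discrete spectrum; conditions for finiteness in this situation were given in \cite{VuZh}. This theorem has no hypothesis, but the masses it provides are not those of known particles.

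Section \ref{sect2} contains an abstract reduction, which is applied to diatomic molecules in Section \ref{sect3}. In Section \ref{sect4} we study the scalar operator through its WKB solutions. Resonances and the scattering length are treated in Section \ref{sect5}. Section \ref{sect6}, on the Efimov effect, can be read independently.

\section{An abstract reduction result}\label{sect2}

Let $\cX\subset\cX'$ and $\cY\subset\cY'$ be continuous inclusions of Banach spaces. We consider bounded operators
$$
A:\cX\to\cX',\quad P:\cY\to\cY',\quad R^-:\cY'\to\cX',\quad R^+:\cX'\to\cY',\quad\Lambda:\cY\to\cY,
$$
such that $R^-\cY\subset\cX$, $R^+\cX\subset\cY$ and $\Lambda R^+R^-=R^+R^-\Lambda=\Lambda$. We set
$$
B^-:=AR^--R^-P,\qquad B^+:=R^+A-PR^+,\qquad Q:=A+R^-\Lambda R^+ .
$$
The following variant of the Feshbach method does not require $R^-R^+$ to be a projection. As in \cite{MaSo2}, the region of nuclear collisions will enter only through its ellipticity.

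\begin{theorem}\label{thabs}
Assume that $P+\Lambda$, $Q$ and $T:=1-R^+Q^{-1}B^-$ are invertible, and set
$$
W:=(R^+B^--B^+Q^{-1}B^-)T^{-1}.
$$
Then $(P+\Lambda)\oplus A$ and $(P+W)\oplus Q$ are equal up to invertible factors on the left and on the right. If the data depend holomorphically on a parameter, so do these factors.
\end{theorem}

\begin{proof}
Let
\begin{equation}\label{grushin}
\cG:=\begin{pmatrix}P&-\Lambda R^+\\ B^-&Q\end{pmatrix}:\ \cY\oplus\cX\to\cY'\oplus\cX'.
\end{equation}
A direct computation gives
\begin{equation}\label{conj}
\begin{pmatrix}1&0\\R^-&1\end{pmatrix}\cG\begin{pmatrix}1&0\\-R^-&1\end{pmatrix}
=\begin{pmatrix}P+\Lambda&-\Lambda R^+\\0&A\end{pmatrix}.
\end{equation}
On the other hand, the Schur complement of $Q$ in $\cG$ is $P+\Lambda R^+Q^{-1}B^-$. Since $\Lambda R^+=R^+Q-PR^+-B^+$, it equals $(P+W)T$.
\end{proof}

\section{Diatomic molecules at threshold}\label{sect3}

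\subsection{The model}

We take two distinguishable nuclei with positive integer charges $Z_1,Z_2$ and masses $M_1,M_2$, and $n=Z_1+Z_2$ electrons of mass $\frac12$. We set $h^2=\frac1{2M_1}+\frac1{2M_2}$, and we keep $\nu_1:=M_2/(M_1+M_2)$ and $\nu_2:=\nu_1-1$ fixed. After removal of the centre of mass, the Hamiltonian is
\begin{align*}
&H=h^2K+\Hel(x),\qquad K=-\Delta_x-|\nu_1\nu_2|\Big(\sum_j\nabla_{y_j}\Big)^2,\\
&\Hel(x)=-\Delta_y-\sum_{i,j}\frac{Z_i}{|y_j-\nu_ix|}+\sum_{j<k}\frac1{|y_j-y_k|}+\frac{Z_1Z_2}{|x|}.
\end{align*}
It acts on $L^2(\R^3_x;\cH_{\rm el})$, where $\cH_{\rm el}\subset\bigwedge^nL^2(\R^3;\C^2)$ is the subspace with a given total spin and a given third component of the spin. We write $x=r\hat x$ with $r=|x|$. The space $H^1_h$ is $H^1$ with the norm $\|\psi\|+\|h\nabla_x\psi\|+\|\nabla_y\psi\|$, and $H_h^{-1}$ is its dual.

Attach the first $Z_1$ electrons to the first nucleus and the others to the second one, and put $\xi_j=y_j-\nu_ix$ if the electron $j$ is attached to the nucleus $i$. Let $\nabla^{(i)}$ be the sum of the $\nabla_{\xi_j}$ over the atom $i$. In the variables $(x,\xi)$,
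\begin{equation}\label{atomic}
\begin{aligned}
&\Hel(x)=\Hat+I(x,\xi),\\
&K=-\Delta_x+2\nabla_x\cdot(\nu_1\nabla^{(1)}+\nu_2\nabla^{(2)})+K_{\rm at},\qquad K_{\rm at}:=-\sum_i|\nu_i|(\nabla^{(i)})^2 .
\end{aligned}
\end{equation}
Here $\Hat$ is the sum of the two atomic Hamiltonians with fixed nuclei, and $I$ is the interaction between the atoms. The operator $\Hat$ acts on the subspace $\cH_{\rm at}$ of $\bigwedge^{Z_1}\otimes\bigwedge^{Z_2}$ with the same spin values as $\cH_{\rm el}$.

Resonances are defined by an analytic distortion \cite{Hu}, which we choose so that it moves each atom rigidly. Let $\omega(x)=\kappa(r/R)x$, where $R\geq1$ and $\kappa$ is smooth, $\kappa=0$ on $[0,3]$, $\kappa=1$ on $[4,\infty)$. Let $b(x,y)=\sum_i\nu_i b_0(|y-\nu_ix|/r)$, where $b_0$ is smooth, $b_0=1$ on $[0,\frac13]$, $b_0=0$ on $[\frac12,\infty)$. For small real $\mu$ we set $x_\mu=r_\mu\hat x:=x+\mu\omega(x)$ and
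$$
F_\mu(x,y):=\big(x_\mu,\,(y_j+\mu b(x,y_j)\omega(x))_{j}\big),\quad U_\mu\psi:=\psi\circ F_\mu,\quad H_\mu:=U_\mu HU_\mu^{-1}.
$$
The map $y\mapsto b(x,y)\omega(x)$ is uniformly Lipschitz and equals $\nu_i\omega(x)$ at $\nu_ix$. Thus each Coulomb term is multiplied by a factor $1+\cO(\mu)$ that is analytic in $\mu$. The family $H_\mu$ extends to small complex $\mu$, and, uniformly in $h$ and $R$,
\begin{equation}\label{Hmu}
H_\mu-H=\cO(|\mu|):\ H^1_h\to H_h^{-1}.
\end{equation}
In the region $|\xi|<r/3$, $H_\mu$ is obtained by replacing $x$ by $x_\mu$ in \eqref{atomic}. It is symmetric for the bilinear pairing $\int\psi\psi'\det dF_\mu$.

We fix $\mu=i\mu'$ with $\mu'>0$ small, and put $\theta=\arctan\mu'$. In the region uncovered by the distortion, the discrete eigenvalues of $H_\mu$ are the eigenvalues and the resonances of $H$. As in \cite{Hu}, they are the poles of the continued matrix elements of the resolvent between entire vectors with Gaussian decay, so they do not depend on the vector field. Everything in this section also holds for $\mu=0$.

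\subsection{General assumptions and reduction}

Let $\lambda_1(r)\leq\lambda_2(r)$ be the first two min-max values of $\Hel(x)$ on $\cH_{\rm el}$. Until the end of Section \ref{sect5} we assume:
\begin{itemize}
\item[(A1)] $E_0:=\inf\sigma(\Hat)$ is a simple isolated eigenvalue on $\cH_{\rm at}$;
\item[(A2)] $\inf_r\lambda_2(r)>E_0$;
\item[(A3)] $V:=\lambda_1-E_0$ is positive on $(0,r_0)$ and negative on $(r_0,\infty)$ for some $r_0>0$, and $V'(r_0)\neq0$.
\end{itemize}
Assumption (A1) holds for hydrogen and helium atoms. The other two describe the curves found numerically for molecules such as H$_2$ and He$_2$; we do not prove them.

Let $\phi_0$ be a real normalised ground state of $\Hat$, and let $\phi^h$ be the one of $\Hat+h^2K_{\rm at}$, with eigenvalue $E_h$. Thus $E_h$ is the exact dissociation threshold. By perturbation theory with Combes-Thomas weights, $E_h-E_0=\cO(h^2)$, and $\phi^h-\phi_0=\cO(h^2)$ in $\la\xi\ra^{-m}H^2$ for every $m$. Let $\Pi_i$ be the average over the simultaneous rotations of the electrons of the atom $i$. By simplicity, $\Pi_i\phi_0=\phi_0$ and $\Pi_i\phi^h=\phi^h$.

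Fix $r_-<r_1<r_0$ so close to $r_0$ that $\sup_{r\geq r_-}\lambda_1<\inf\lambda_2$, and let $\Omega=\{|x|>r_-\}$. Since $\Omega$ is simply connected, $\Hel(x)$ has a real normalised ground state $\Phi(x)$ that is continuous on $\Omega$. It is invariant under the simultaneous rotations of $x$ and $y$.

For $f(x,\xi)$ with values in $\cH_{\rm at}$, let $\cA f$ be the signed sum of its images under the $\binom n{Z_1}$ ways of distributing the electrons, divided by $\binom n{Z_1}^{1/2}$. We set $[f]:=\cA(\chi(|\xi|/r)f)$, where $\chi$ is a cut-off function supported in $[0,\frac14)$ and equal to $1$ near $0$. The terms of $[f]$ have disjoint supports. We denote by $\la\cdot,\cdot\ra_y$ the bilinear pairing in the electronic variables.

The first lemma is essentially known \cite{MoSi, AnSi}. We recall the proof because we need derivatives.

\begin{lemma}\label{lemexp}
There are real numbers $V_k$ and real rotation invariant functions $\phi_k(\hat x,\xi)$, smooth in $\hat x$ with values in every $\la\xi\ra^{-m}H^2$, with the following properties. Set
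$$
V^M=\sum_{k=6}^MV_kr^{-k},\qquad\Phi^M=\phi_0+\sum_{k=3}^Mr^{-k}\phi_k .
$$
For every $M$, the function $V-V^M$ with all its derivatives, and $\Phi-[\Phi^M]$ with its derivatives of order $\leq2$ in $(x,y)$, are $\cO(r^{-M-1})$ (the latter in $L^2_y$, for a suitable sign of $\Phi$). Moreover, $C_6:=-V_6>0$, $V_7=0$, and
\begin{equation}\label{newton}
\Pi_1\phi_k=\Pi_2\phi_k=0\qquad(k=3,4,5).
\end{equation}
\end{lemma}

\begin{proof}
For $|\xi|\leq r/4$ we have the multipole expansion $I\sim\sum_{k\geq3}r^{-k}I_k(\hat x,\xi)$, where $I_k$ is a homogeneous polynomial of degree $k-1$ in $\xi$. Both atoms are neutral, so Newton's theorem gives $\Pi_iI=0$ there. The reduced resolvent of $\Hat$ at $E_0$ preserves polynomial weights. Hence the Rayleigh-Schr\"odinger recursion defines a formal eigenvalue and a normalised formal eigenvector. For $k=3,4,5$ it gives $V_k=0$ and $\phi_k=-(\Hat-E_0)^{-1}I_k\phi_0$, whence \eqref{newton}. Next, $V_6=\la I_3\phi_0,\phi_3\ra_y<0$, and $V_7=2\la I_4\phi_0,\phi_3\ra_y=0$ by parity in $\xi$. The function $[\Phi^M]$ is a quasimode with error $\cO(r^{-M-1})$. By (A2), the estimates without $x$-derivatives follow, in $H^2_y$.

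For $x$ near a point $x^0$, we use Hunziker's change of variables $y_j\mapsto y_j+b(x^0,y_j)(x-x^0)$. It turns $\Hel(x)$ into an analytic family of operators $H^2\to L^2$, uniformly in $x^0\in\Omega$. So $V$ and the transform of $\Phi$ have uniformly bounded $x$-derivatives of all orders, the latter in $H^2_y$. The same is true of $[\Phi^M]$, since the change of variables translates each atom on its support. As $M$ is arbitrary, interpolation gives the decay of the derivatives. In the original variables, each $x$-derivative costs at most one $y$-derivative.
\end{proof}

We define $\beta$ and $\eps_h$ by \eqref{scales}, and take $R=\beta$ in the distortion. Let $\eta=\eta(r/\beta)$ be a cut-off function equal to $0$ for $r\leq\beta$ and to $1$ for $r\geq2\beta$. We set
$$
V_h:=(1-\eta)V+\eta V^{10}(r_\mu),\qquad P:=-h^2\Delta_\mu+V_h\quad\text{on }\Omega,
$$
with the Dirichlet condition, where $\Delta_\mu$ is the Laplacian in the variable $x_\mu$. The next lemma corrects the electronic state so that it fits the exact threshold.

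\begin{lemma}\label{lemstate}
There is a rotation invariant function $\Phi_h:\Omega\to\cH_{\rm el}$ such that $\la\Phi_h,\Phi_h\ra_y=1$, $\|\nabla_{x,y}\Phi_h\|_{L^2_y}=\cO(1)$, $\|\Phi_h-\Phi\|_{L^2_y}=\cO(h)$, and
$$
(H_\mu-E_h)\Phi_h=V_h\Phi_h+h^2\rho_h,\qquad\|\rho_h\|_{L_y^2}=\cO(r^{-3}),\qquad\la\Phi_h,\rho_h\ra_y=\cO(r^{-6}),
$$
uniformly on $\Omega$ for small $h$. For $r\geq2\beta$ it is of the form $[f]$.
\end{lemma}

\begin{proof}
Put $\hat\Phi=(1-\eta)\Phi+\eta[\Phi^{10}(x_\mu)]$, $\Phi'=\hat\Phi-[\phi_0]$, $d=\phi^h-\phi_0$, and
$$
\tilde\Phi:=\hat\Phi+[d]=[\phi^h]+\Phi'.
$$
We omit the index $\mu$ on $\Hel$, $K$ and $I$. On the support of $\eta$ we have $r^{-11}=\cO(h^2r^{-6})$. Therefore both $(\Hel-E_0-V_h)\hat\Phi$ and $\la\hat\Phi,\hat\Phi\ra_y-1$ are $\cO(h^2r^{-6})$. By \eqref{atomic},
$$
(H_\mu-E_h)[\phi^h]-(\Hel-E_0)[\phi_0]=[Id]+\cO(h^2r^{-\infty}).
$$
Adding these relations, we obtain
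\begin{equation}\label{resid}
(H_\mu-E_h-V_h)\tilde\Phi=[(I-V_h)d]+(h^2K+E_0-E_h)\Phi'+\cO(h^2r^{-6}).
\end{equation}
By Lemma \ref{lemexp}, $\Phi'=\sum_{k=3}^5[r_\mu^{-k}\phi_k]+\cO(r^{-6})$, with two derivatives. Hence \eqref{resid} is $\cO(h^2r^{-3})$, and its pairing with $\Phi'$ is $\cO(h^2r^{-6})$.

Consider its pairing with $[\phi^h]$, in which the cut-off function contributes $\cO(h^2r^{-\infty})$. The term $Id$ gives nothing, by Newton's theorem. Each of the functions $\phi^h$, $K_{\rm at}\phi^h$, $\nabla^{(1)}\phi^h$, $\nabla^{(2)}\phi^h$ is invariant under the rotations of at least one atom. By \eqref{newton}, they are orthogonal to $\phi_3,\phi_4,\phi_5$ and to their derivatives in $\hat x$. In view of \eqref{atomic}, this pairing is $\cO(h^2r^{-6})$ too.

For the same reason,
$$
\la\tilde\Phi,\tilde\Phi\ra_y=\la\hat\Phi,\hat\Phi\ra_y+2\la\Phi',[d]\ra_y+\|[\phi^h]\|^2-\|[\phi_0]\|^2=1+\cO(h^2r^{-6}),
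$$
with two derivatives. So $\Phi_h:=\la\tilde\Phi,\tilde\Phi\ra_y^{-1/2}\tilde\Phi$ has all the stated properties.
\end{proof}

Let $\cN$ be the Hilbert space of the functions on $\Omega$ that vanish on $\partial\Omega$ and satisfy
$$
N(u)^2:=\int_\Omega\big(|h\nabla u|^2+r^{-6}|u|^2\big)dx<\infty .
$$
Its elements need not tend to $0$ at infinity. We denote by $N_0(u)$ and $N_\infty(u)$ the same expression with the integral restricted to $r<r_1$ and to $r>\beta$, respectively. The norm of the dual space $\cN^*\subset H^{-1}(\Omega)$ (the map being restriction to $H^1_0$) is denoted by $\|\cdot\|_*$. Equations in $\cN^*$ are understood in the sense of distributions. We also use the equivalent norm
$$
|||u|||:=hN(u)+N_0(u).
$$

\begin{theorem}\label{thred}
There is $\delta>0$ such that, for small $h$ and $|z|<\delta$, there is a rotation invariant operator $W(z):\cN\to\cN^*$, holomorphic in $z$, with
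\begin{equation}\label{estW}
\|W(z)u\|_*\leq Ch|||u|||
\end{equation}
and the following property. In each sector of angular momentum, $H_\mu-E_h-z$ is Fredholm, or invertible, if and only if $P-z+W(z):H_0^1(\Omega)\to H^{-1}(\Omega)$ is. The two families have the same characteristic values, with the same multiplicities.
\end{theorem}

\begin{proof}
Let $\chi_0(r)$ vanish for $r$ near or below $r_-$, and be equal to $1$ for $r\geq r_1$. Let $\Lambda(r)\geq0$ be smooth, supported in $[r_1,\infty)$, constant for large $r$, and such that $\inf(V+\Lambda)>0$. We apply Theorem \ref{thabs} to $A=H_\mu-E_h-z$ and $P-z$, with $\cX=H^1_h$, $\cY=H^1_0(\Omega)$, their duals, and
$$
R^-u:=\chi_0u\Phi_h,\qquad R^+\psi:=\chi_0\la\Phi_h,\psi\ra_y .
$$
On the support of $\Phi_h$, $\det dF_\mu$ is the Jacobian of $x\mapsto x_\mu$. Hence $R^+$ and $B^+$ are the transposes of $R^-$ and $B^-$.

By (A2) and (A3), $\Hel(x)-E_0+\Lambda\la\Phi,\cdot\ra_y\Phi$ is bounded below by a positive constant, for all $x\neq0$. Also $\Hel(x)\geq-\frac12\Delta_y-C$. With \eqref{Hmu}, this shows that $\re Q$ is uniformly coercive on $H^1_h$ when $\mu$, $z$ and $h$ are small. Thus $Q^{-1}=\cO(1):H_h^{-1}\to H^1_h$. In the same way, $P-z+\Lambda$ is invertible.

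By Lemma \ref{lemstate}, with $\nabla_\mu$ denoting the distorted $x$-gradient,
$$
B^-u=-([h^2\Delta,\chi_0]u)\Phi_h-2h^2\nabla_\mu(\chi_0u)\cdot\nabla_\mu\Phi_h+h^2\chi_0u\rho_h .
$$
So $B^-=\cO(h):\cN\to L^2$, and $B^+=\cO(h):L^2\to\cN^*$. Since $\la\Phi_h,\nabla_\mu\Phi_h\ra_y=0$,
\begin{equation}\label{diag}
R^+B^-=-\chi_0[h^2\Delta,\chi_0]+h^2\chi_0^2\la\Phi_h,\rho_h\ra_y,\qquad\|R^+B^-u\|_*\leq Ch|||u|||.
\end{equation}
Finally, $T-1=\cO(h):\cN\to H^1_h$. Therefore $T$ is invertible on $H^1_0$ and on $\cN$, and $|||T^{-1}u|||\leq C|||u|||$. This proves \eqref{estW}.
\end{proof}

\section{WKB solutions at threshold}\label{sect4}

We fix an angular momentum $\ell$ (with third component $0$), and we put $z=\eps_h\zeta$, $s=r/\beta$. The limit equation is
\begin{equation}\label{univ}
-f''+\big(\ell(\ell+1)s^{-2}-s^{-6}\big)f=\zeta f .
\end{equation}
By the Liouville-Green approximation (\cite{Ol}, Chapter 6), for each $\alpha\in\R$ it has a unique solution $f_\alpha(s,\zeta)$ such that, as $s\to0_+$,
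\begin{equation}\label{falpha}
f_\alpha=s^{3/2}\big(\cos(\alpha-\tfrac1{2s^2})+\cO(s^2)\big),\qquad f'_\alpha=-s^{-3/2}\big(\sin(\alpha-\tfrac1{2s^2})+\cO(s^2)\big).
\end{equation}
It is entire in $\zeta$. For $\zeta$ in $\cZ:=\{\zeta\neq0\,;\,-2\theta<\arg\zeta<2\pi-2\theta\}$, let $e(s,\zeta)$ be the solution that is asymptotic to $e^{i\sqrt\zeta s}$ at infinity along $\arg s=\theta$. We set
$$
\cF_\ell(\zeta,\alpha):=f_\alpha e'-f_\alpha'e,\qquad\alpha(h):=\frac Sh-\frac\pi4,
$$
with $S$ as in \eqref{action}. The function $\cF_\ell$ contains no parameter of the molecule.

Writing $u=f(r)Y_{\ell,0}(\hat x)/r_\mu$, the equation $(P-z)u=0$ becomes
\begin{equation}\label{radial}
-h^2\frac{d^2f}{dr_\mu^2}+\Big(V_h+\frac{h^2\ell(\ell+1)}{r_\mu^2}-z\Big)f=0,
\end{equation}
and $N(u)$ is equivalent to the norm in $L^2(dr)$ of
$$
|f|_r:=r^{-3}|f|+h|f'-f/r|+h\ell|f|/r .
$$
We consider two cases: either $\zeta$ stays in a compact set $\cK\subset\cZ$, or $\mu=\ell=\zeta=0$. We call $(f(\beta),\beta f'(\beta))$ the data of a solution $f$.

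\begin{proposition}\label{propWKB}
In both cases, \eqref{radial} has a solution $f_h$ that vanishes at $r_-$ and has data $(f_{\alpha(h)},f'_{\alpha(h)})(1)+\cO(h|\ln h|)$. In the first case it has a decaying solution $e_h$ with data $(e,e')(1)+\cO(h)$, and $f_h,e_h$ are holomorphic in $\zeta$. If $g$ is any solution with bounded data, then
\begin{equation}\label{inner}
|f_h|_r\leq C\beta^{-3/2}m(r),\qquad|f_h|_r|g|_{r'}\leq C\beta^{-3}m(r)m(r')\qquad(r\leq r'\leq\beta),
\end{equation}
where $m(r):=r^{-3/2}(1+|r-r_0|^{-1/4})\in L^2(r_-,\infty)$.
\end{proposition}

\begin{proof}
Fix $r_2>r_0$. On $[r_-,r_2]$ the potential in \eqref{radial} is $V+\cO(h^2)$, and $V$ has one simple zero. By the uniform Airy approximations (\cite{Ol}, Chapter 11), we can choose $f_h'(r_-)$, independently of $\zeta$, so that near $r_2$
\begin{equation}\label{airy}
f_h=(h/\beta)^{1/2}|V|^{-1/4}\Big(\cos\Big(\frac1h\int_{r_0}^r|V|^{1/2}-\frac\pi4\Big)+\cO(h)\Big),
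\end{equation}
with the corresponding formula for $hf_h'$.

On $[r_2,\beta]$ we use the variable $t$ defined by $\frac1{2t^2}=\frac1h\int_r^\infty|V|^{1/2}$. The phase in \eqref{airy} is then $\alpha(h)-\frac1{2t^2}$. By Lemma \ref{lemexp}, $t=(r/\beta)(1+\cO(r^{-2}))$, and this relation can be differentiated. The substitution $f=(\beta\,dt/dr)^{-1/2}w(t)$ turns \eqref{radial} into \eqref{univ} in the variable $t$, with an additional potential $q(t)=\cO(r^{-2}t^{-2})=\cO(ht^{-4})$. At $t_2:=t(r_2)\asymp h^{1/2}$, the errors in \eqref{falpha} are $\cO(h)$. The solutions of \eqref{univ} are $\cO(t^{3/2})$, and
$$
\int_{t_2}^{t(\beta)}t^3|q(t)|\,dt=\cO(h|\ln h|).
$$
Variation of constants now gives the data of $f_h$.

The same argument shows that $|g|_r\leq C\beta^{-3/2}r^{-3/2}$ on $[r_2,\beta]$. On $[r_-,r_2]$, the Airy approximations bound $|f_h|_r$ and $|g|_r$ by $C\beta^{-3/2}m(r)e^{\mp d(r)/h}$, respectively, where $d(r)=\int_r^\infty V_+^{1/2}$ is non-increasing. This proves \eqref{inner}.

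For $r\geq\beta$, \eqref{radial} is \eqref{univ} on the contour $r_\mu/\beta$, with an additional potential $\cO(hs^{-8})$. The usual Volterra equation gives $e_h$.
\end{proof}

In particular, in the first case,
\begin{equation}\label{wronsk}
\cF_{\ell,h}(\zeta):=\beta(f_he_h'-f_h'e_h)(\beta)=\cF_\ell(\zeta,\alpha(h))+\cO(h|\ln h|).
\end{equation}
The zeros of this Wronskian, with their orders, are the eigenvalues of $P/\eps_h$ in the sector $\ell$, with their algebraic multiplicities.

\begin{proposition}\label{propgreen}
In the first case, if $\cF_{\ell,h}(\zeta)\neq0$, then
$$
|||(P-z)^{-1}v|||\leq C|\cF_{\ell,h}(\zeta)|^{-1}\|v\|_* .
$$
In the second case, $P$ has a right inverse $\cE:\cN^*\to\cN$ on radial functions, with
$$
|||\cE v|||\leq C\|v\|_*,\qquad N_\infty(\cE v)\leq C(h\beta)^{-1}\|v\|_* .
$$
\end{proposition}

\begin{proof}
In the first case take $g=e_h$. In the second one, take for $g$ the real solution whose data are orthogonal to those of $f_h$ and such that $\beta(f_hg'-f_h'g)=1$. Up to the inverse of this Wronskian and to a sign, the operator to be estimated has the kernel $\beta h^{-2}f_h(r_<)g(r_>)$, where $r_<$ and $r_>$ are the smaller and the larger of $r,r'$.

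An element $v$ of $\cN^*$ acts on $f$ by integrating $r^{-3}f$, $h(f'-f/r)$ and $h\ell f/r$ against functions whose $L^2$-norms are $\cO(\|v\|_*)$. We apply the kernel and differentiate. This produces a local term that is $\cO(\|v\|_*)$ in $L^2$, and integral operators on $L^2(dr)$ dominated by
$$
k(r,r'):=\beta h^{-2}|f_h|_{r_<}|g|_{r_>}.
$$
By \eqref{inner}, the part $r,r'\leq\beta$ of $k$ has Hilbert-Schmidt norm $\cO(h^{-2}\beta^{-2})=\cO(h^{-1})$.

For $r\geq\beta$ we have, in the first case,
$$
|f_h|_r\leq Ch\beta^{-1}e^{\gamma r/\beta},\qquad|g|_r\leq Ch\beta^{-1}e^{-\gamma r/\beta},\qquad\gamma:=\im((1+\mu)\sqrt\zeta)\geq1/C .
$$
In the second case the solutions are of the form $c_1s+c_2+\cO(s^{-3})$, and $|f_h|_r+|g|_r\leq Ch/r$. In both cases the part $r,r'\geq\beta$ of $k$ has norm $\cO(1)$, and the mixed part has Hilbert-Schmidt norm $\cO(\beta h^{-2}\cdot\beta^{-3/2}\cdot h\beta^{-1/2})=\cO((h\beta)^{-1})$. This gives the bounds on $N$ and $N_\infty$.

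Finally, we test the equation with $\chi^2\bar u$, where $\chi=1$ on $[r_-,r_1]$ and $\chi$ is supported in $r<r_0$. Since $V>0$ there,
\begin{equation}\label{ellip}
N_0(u)\leq C\|(P-z)u\|_*+ChN(u),
\end{equation}
which gives the bounds on $N_0$.
\end{proof}

\section{Location of resonances, and scattering length}\label{sect5}

\subsection{Eigenvalues and resonances}

\begin{theorem}\label{thres}
Assume {\rm(A1)--(A3)}. Let $\ell\geq0$, and let $\cK\subset\cZ$ be compact. There is $C>0$ such that the following holds for small $h$. Let $D\subset\cK$ be a Jordan domain with piecewise smooth boundary, such that $|\cF_\ell(\cdot,\alpha(h))|\geq Ch|\ln h|$ on $\partial D$. Then the number of eigenvalues and resonances of $H$ with angular momentum $\ell$ in $E_h+\eps_hD$ is equal to the number of zeros of $\cF_\ell(\cdot,\alpha(h))$ in $D$. Both are counted with multiplicity, the rotational factor $2\ell+1$ being omitted.
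\end{theorem}

In particular, a zero $\zeta$ that stays in a compact subset of $\cZ$, and at which $\partial_\zeta\cF_\ell$ stays away from $0$, corresponds to exactly one eigenvalue or resonance,
\begin{equation}\label{rho}
\rho=E_h+C_6^{-1/2}h^3\big(\zeta+\cO(h|\ln h|)\big).
\end{equation}

\begin{proof}
Set $P_t(z)=P-z+tW(z)$ for $0\leq t\leq1$. We first check that it is Fredholm for $\zeta\in\cK$. Let $\chi_1^2+\chi_2^2=1$ be a partition of unity in $r/\beta$, with $\chi_1$ compactly supported and $\chi_2$ supported in $r\geq4\beta$. We test $P_t(z)u$ with $\chi_1^2\bar u$ and take the real part. We then test it with $\chi_2^2\bar u$, and use that $|(1+\mu)^{-2}p-zq|\geq(p+|z|q)/C$ for $p,q\geq0$. The contribution of $W$ is $\cO(h)N(u)^2$, and its part involving $h\nabla u$ can be absorbed. We obtain
$$
\|u\|_{H^1}\leq C_h\big(\|P_t(z)u\|_{H^{-1}}+\|r^{-3}u\|\big).
$$
The last term is compact, so $P_t(z)$ is semi-Fredholm. Its index is that of $P-z$, namely $0$.

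Let $\zeta\in\partial D$. By \eqref{estW}, \eqref{wronsk} and Proposition \ref{propgreen}, $(P-z)^{-1}W(z)$ has norm less than $1$ for $|||\cdot|||$. So $P_t(z)$ is injective, hence invertible. By \cite{GoSi}, the total multiplicity of the characteristic values of a holomorphic Fredholm family is constant under a deformation that keeps it invertible on the boundary. At $t=0$ it is the number of zeros of $\cF_{\ell,h}$ in $D$. We conclude by \eqref{wronsk}, Rouch\'e's theorem and Theorem \ref{thred}.
\end{proof}

\begin{remark}\rm
For $\zeta>0$, $f_\alpha$ is real and $e$ has non-zero flux, so $\cF_\ell(\zeta,\alpha)\neq0$. Thus there are no embedded eigenvalues in the region considered, and the widths in \eqref{rho} are exactly of order $h^3$.

Such resonances exist for every $\ell\geq1$. Indeed, for $\alpha_\ell=(2\ell+3)\pi/8$, the function $f:=f_{\alpha_\ell}(\cdot,0)=\frac12\sqrt{\pi s}\,J_{(2\ell+1)/4}(\frac1{2s^2})$ is $\cO(s^{-\ell})$ at infinity. Let $\zeta\to0$ with $|\arg\zeta|\leq\theta$. By its Volterra equation, a constant multiple $\tilde e$ of $\zeta^{\ell/2}e$ tends to $f$, and is uniformly $\cO(|s|^{-\ell})$ on the contour. Its Wronskian with $f_{\alpha_\ell}(\cdot,\zeta)$ is $\zeta\int f\tilde e$, and its Wronskian with $f_{\alpha_\ell+\pi/2}$ tends to $1$. Hence $\cF_\ell(\zeta,\alpha_\ell-\sigma)$ is a non-zero multiple of
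$$
\zeta\big(\|f\|^2+o(1)\big)\cos\sigma-\big(1+o(1)\big)\sin\sigma .
$$
For small $\sigma>0$ it has a simple zero $\zeta\sim\sigma/\|f\|^2$. This zero is not real. It lies in the lower half-plane, by Theorem \ref{thres} and the self-adjointness of $H$. So $H$ has a non-real resonance \eqref{rho} for all large $1/h$ in a periodic family of intervals.
\end{remark}

\subsection{The threshold itself}

Now $\mu=0$. The function $\Theta:=\cA\phi^h$ describes the two atoms at rest, and $(H-E_h)\Theta=\cA(I\phi^h)$.

\begin{definition}
A zero energy state is a rotation invariant solution of $H\psi=E_h\psi$ of the form $\psi=u(r)\Theta+v$, with $u\in H^1_{\rm loc}(\R^3)$, $\nabla u\in L^2$ and $v\in H^1$. We set
$$
c(\psi):=\lim_{r\to\infty}u(r),\qquad\cT(\psi):=\int\la(H-E_h)\Theta,\psi\ra_y\,dx,\qquad a:=\frac{\cT(\psi)}{4\pi h_*^2\,c(\psi)},
$$
where $h_*^2=\sum_i(2M_i+Z_i)^{-1}=h^2(1+\cO(h^2))$. The number $a\in\C\cup\{\infty\}$ is the scattering length.
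\end{definition}

This is the usual expression of minus the elastic amplitude at zero energy. The integral converges, since $(H-E_h)\Theta=\cO(r^{-3})$ and $\la(H-E_h)\Theta,\Theta\ra_y=\cO(r^{-\infty})$ at infinity. If $\psi\in L^2$, then $\cT(\psi)=0$. To see this, test the equation with $\chi(X/L)\phi^h$, where $X$ joins the centres of mass of the atoms, and let $L\to\infty$. Thus $a=\infty$ means that $E_h$ is a threshold resonance: $c(\psi)=0$, but $\psi\notin L^2$.

\begin{theorem}\label{thGF}
Assume {\rm(A1)--(A3)}. For small $h$, the zero energy states form a space of dimension one, on which $(c,\cT)$ does not vanish identically, and
$$
a(h)=\frac{2\pi\beta}{\Gamma(1/4)^2}\big(1-\tan\tau(h)\big),\qquad\tau(h)=\frac Sh-\frac\pi8+\cO(h|\ln h|),
$$
with $\tau$ real and continuous. In particular, for every large integer $k$, the threshold is a resonance for some $h_k$ with $S/h_k=(k+\frac58)\pi+\cO(k^{-1}\ln k)$.
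\end{theorem}

\begin{proof}
The difference $\Phi_h-\Theta$ and its gradient are $\cO(r^{-3})$. So the zero energy states are the invariant solutions of the form $\psi=R^-u+v$, with $u\in\cN$ and $v\in H^1$. The pair $(u,v)$ is defined up to the addition of $(w,-R^-w)$ with $w\in H^1_0$. As $P+\Lambda$ is invertible, exactly one choice annihilates the first row of \eqref{grushin}. By \eqref{conj}, $\psi$ is a solution if and only if the second row then vanishes too. As in the proof of Theorem \ref{thabs}, this means
$$
v=-Q^{-1}B^-u,\qquad(P+W(0))\tilde u=0,\qquad\tilde u:=Tu=u+R^+v .
$$
The radial kernel of $P$ in $\cN$ is spanned by $u_0:=\beta f_h/r$. By Proposition \ref{propgreen} and \eqref{estW}, the solutions $\tilde u$ are therefore the multiples of $(1+\cE W(0))^{-1}u_0$, and we take this one. The bounds on $|f_h|_r$ and \eqref{ellip} give $|||u_0|||=\cO(h\beta^{-1/2})$. Hence
\begin{equation}\label{close}
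N(u)=\cO(\beta^{-1/2}),\qquad N_\infty(\tilde u-u_0)=\cO(h\beta^{-3/2}).
\end{equation}

Write $f_h=c_1s+c_2+\cO(s^{-3})$ at infinity. For radial $w$ we have $|w(\infty)|\leq C\beta^{3/2}N_\infty(w)$, by scaling. Thus $c(\psi)=c_1+\cO(h)$.

The function $\Theta-R^-\eta$ and its gradient are $\cO(r^{-3})$. By Green's formula with a cut-off at $r=L$, whose error is $\cO(1/L)$, we can replace $\Theta$ by $R^-\eta$ in $\cT(\psi)$. By \eqref{diag} and the bound on $B^-$, we get
$$
\cT(\psi)=\int(P\eta)\tilde u+\int(R^+B^-\eta)u+\int\la B^-\eta,v\ra_y=\int(P\eta)\tilde u+\cO\big(h^2N(\eta)N(u)\big).
$$
Here $N(\eta)=\cO(\beta^{-3/2})$, and $P\eta=\cO(r^{-6})$ is supported in $r\geq\beta$. Moreover,
$$
\int(P\eta)u_0=4\pi h^2\lim_{r\to\infty}r^2u_0'=-4\pi h^2\beta c_2 .
$$
With \eqref{close}, this gives $\cT(\psi)=-4\pi h_*^2\beta(c_2+\cO(h))$.

It remains to compute $c_1,c_2$. For $\ell=\zeta=0$, the solutions of \eqref{univ} are combinations of $g_\pm=\frac12\sqrt{\pi s}\,J_{\pm1/4}(\frac1{2s^2})$. Put $\tau_0=\alpha(h)+\pi/8$. The asymptotics of the Bessel functions at infinity give
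$$
f_{\alpha(h)}=\sqrt2\cos\tau_0\;g_-+(\sin\tau_0-\cos\tau_0)\,g_+ .
$$
From their behaviour at $0$, Proposition \ref{propWKB}, and the bound $\cO(hs^{-8})$ on the additional potential for $s\geq1$, we obtain
$$
c_1=\frac{\sqrt\pi\cos\tau_0}{\Gamma(3/4)}+\cO(h|\ln h|),\qquad c_2=\frac{\sqrt\pi(\sin\tau_0-\cos\tau_0)}{2\sqrt2\,\Gamma(5/4)}+\cO(h|\ln h|).
$$
The main terms are the image of $(\cos\tau_0,\sin\tau_0)$ under a fixed invertible matrix. All the objects in the construction are real and continuous in $h$. Up to a common factor, the errors therefore amount to a continuous change $\cO(h|\ln h|)$ of $\tau_0$. Since $\Gamma(3/4)/(2\sqrt2\,\Gamma(5/4))=2\pi/\Gamma(1/4)^2$, the theorem follows.
\end{proof}

\section{The Efimov effect for Coulomb molecules}\label{sect6}

The notation of this section is independent of the previous ones. For a finite set $\cS$ of distinguishable particles in $\R^3$, with masses $m_j>0$ and charges $q_j=\pm1$, let $H(\cS)$ be the operator
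$$
-\sum_j\frac1{2m_j}\Delta_j+\sum_{j<k}\frac{q_jq_k}{|x_j-x_k|}
$$
with the centre of mass removed, and let $E(\cS)=\inf\sigma(H(\cS))$. This number is continuous and non-increasing in each mass, and homogeneous of degree one in all of them. It is unchanged if the centre of mass is kept. The energy $E(\cP)$ of a partition $\cP$ of $\cS$ is the sum of the energies of its parts. By the HVZ theorem \cite{CFKS}, the essential spectrum of $H(\cS)$ is the half-line starting at the least energy of a partition into two parts.

An \emph{atom} is a pair of opposite charges. With masses $M,m$, its energy is $e(M,m)=-\frac{Mm}{2(M+m)}$. A \emph{fragment} is an atom or a single particle. Two disjoint sets \emph{bind} if $E(\cS\cup\cS')<E(\cS)+E(\cS')$.

\begin{theorem}\label{thEf}
There are masses for three atoms $A=\{a^+,a^-\}$, $B=\{b^+,b^-\}$, $C=\{c^+,c^-\}$ such that, with $H=H(A\cup B\cup C)$ and $\Sigma=E(A)+E(B)+E(C)$:
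\begin{itemize}
\item[(i)] no two of $A,B,C$ bind, and every partition that splits one of these atoms has energy strictly larger than $\Sigma$; in particular, $\sigma_{\rm ess}(H)=[\Sigma,\infty)$;
\item[(ii)] for some $c>0$ and all small $\lambda>0$, $H$ has at least $c|\ln\lambda|$ eigenvalues below $\Sigma-\lambda$.
\end{itemize}
The same statement holds for five particles, with $C=\{c^+\}$.
\end{theorem}

By (i), no break-up with energy $\Sigma$ has two charged parts, so the eigenvalues in (ii) are not a Rydberg series. Five is the least number of charges that can form three clusters of which at most one is charged. In our example, particles with the same charge have different masses, so no symmetry has to be imposed.

\subsection{Critical pairs}

We say that two fragments $F,F'$, at least one of which is an atom, form a \emph{critical pair} if they do not bind, if they bind for some arbitrarily close values of the masses, and if every partition of $F\cup F'$ that splits $F$ or $F'$ has energy larger than $e:=E(F)+E(F')$.

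We choose linear coordinates $X=(x,\xi)$, continuous in the masses, in which the kinetic energy is $-\Delta_X$. Here $x$ is proportional to the vector joining the two centres of mass, and $\xi$ is internal to the fragments. Let $\phi(\xi)>0$ be the normalised product of the ground states, $\Pi$ the projection on $\phi$, and $I$ the interaction between $F$ and $F'$. By neutrality, Hardy's inequality in $\xi$ and Newton's theorem,
\begin{equation}\label{decayI}
\|I\phi\|_{L^2_\xi}=\cO(\la x\ra^{-2}),\qquad V_1(x):=\int I\phi^2d\xi=\cO(e^{-|x|/C}).
\end{equation}

For three charges, the absence of a threshold eigenvalue in a related situation is proved in \cite{Gr1}. We need the precise behaviour at infinity.

\begin{proposition}\label{propcrit}
For a critical pair, $H(F\cup F')\psi=e\psi$ has a real solution $\psi=u(|x|)\phi+v$, with $u\in H^1_{\rm loc}(\R^3)$, $v\in H^1$, $\Pi v=0$, and, as $r\to\infty$,
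$$
u(r)=r^{-1}+\cO(r^{-3/2}),\qquad u'(r)=-r^{-2}+\cO(r^{-5/2}).
$$
\end{proposition}

\begin{proof}
\emph{Existence.} Let $q$ be the quadratic form of $H(F\cup F')-e$. We use the IMS formula with a Ruelle-Simon partition of unity \cite{CFKS}, and call $j_0$ the function attached to the partition $\{F,F'\}$. All the other partitions into two parts have energy larger than $e$. So, for some $\delta>0$,
$$
q(v)\geq\delta\|v\|^2-\delta\|\Pi j_0v\|^2-C\|\la X\ra^{-1/2}v\|^2 .
$$
On the support of $1-j_0$ we have $\la X\ra\leq C\la\xi\ra$. If $\Pi v=0$, it follows that $\|\Pi j_0v\|=\|\Pi(1-j_0)v\|\leq C\|\la X\ra^{-1}v\|$. Also $q(v)\geq\frac12\|\nabla v\|^2-C\|v\|^2$. Using \eqref{decayI}, we obtain, with another $\delta>0$,
\begin{equation}\label{coerc}
q(u\phi+v)\geq\delta\big(\|\nabla u\|^2+\|v\|^2_{H^1}\big)-C\|\la x\ra^{-2}u\|^2-C\|\la X\ra^{-1/2}v\|^2 .
\end{equation}
This holds uniformly for masses near the given ones.

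Take a sequence of masses that converges to the given ones and for which the pair binds. By the HVZ theorem there are ground states $u_k\phi_k+v_k$, which are positive and rotation invariant. We normalise them by $\|\nabla u_k\|^2+\|v_k\|_{H^1}^2=1$. For them, the left-hand side of \eqref{coerc} is negative, and the last two terms are compact on $\dot H^1\oplus H^1$. So a subsequence has a weak limit $(u,v)\neq0$. Then $\psi=u\phi+v$ is a non-negative invariant solution. By Harnack's inequality \cite{AiSi}, it is continuous and strictly positive.

We have $\Delta u=V_1u+\int I\phi v\,d\xi$. By \eqref{decayI}, the $L^1$-norm of this function on $|x|>r$ is $\cO(r^{-1/2})$. As $u\in\dot H^1$ is radial, $r^2u'=-c_0+\cO(r^{-1/2})$ and $u=c_0/r+\cO(r^{-3/2})$, for some $c_0\geq0$.

\emph{The constant $c_0$ is positive.} Put $G=\ln(\psi/\phi)$. For real $\chi\in C_0^\infty(\R^3)$, the ground state representation, with a cut-off in $\xi$ and Fatou's lemma, gives
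\begin{equation}\label{picone}
\int\big(|\nabla\chi|^2+V_1\chi^2\big)dx=q(\chi\phi)\geq\iint|\nabla_X\chi-\chi\nabla_XG|^2\phi^2\,dx\,d\xi .
\end{equation}
The measure $\phi^2d\xi$ satisfies a Poincar\'e inequality, because of the spectral gap above $\phi$. As $G$ is locally bounded, \eqref{picone} shows that $G\in H^1_{\rm loc}(\R^3;L^2(\phi^2d\xi))$. Its mean $\bar G=\int G\phi^2d\xi$ is radial. By Jensen's inequality, $u=\int e^G\phi^2d\xi\geq e^{\bar G}$, and the right-hand side of \eqref{picone} is at least $\int|\nabla\chi-\chi\nabla\bar G|^2dx$. Taking $\chi=k(r)/r$, we find that $w:=\bar G+\ln r$ satisfies
$$
w''+w'^2\leq V_1
$$
in the sense of distributions on $(0,\infty)$. Hence $p:=w'+\int_r^\infty V_1$ satisfies $p'\leq-w'^2$. If $p$ were negative somewhere, we would have $p<0$ and $p'\leq-p^2/4$ on a half-line, which is impossible. So $w'\geq-\int_r^\infty|V_1|$, and $w$ is bounded below at infinity. Since $ru\geq e^w$, we get $c_0>0$. We divide $\psi$ by $c_0$.
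\end{proof}

\subsection{Three fragments}

The variational approach to the Efimov effect goes back to \cite{OvSi, Ta}. We insert the solutions just constructed into Efimov's zero-range wave function \cite{Ef}.

\begin{proposition}\label{propEf}
Let $A,B$ be atoms and $C$ a fragment. If the pairs $(A,B)$ and $(B,C)$ are critical, then the spectral subspace of $H(A\cup B\cup C)$ below $\Sigma-\lambda$ has dimension at least $c|\ln\lambda|$, for some $c>0$ and all small $\lambda>0$.
\end{proposition}

\begin{proof}
Let $Z\in\R^6$ describe the relative positions of the three centres of mass, with kinetic energy $-\Delta_Z$. Let $(x_1,y_1)$ and $(x_2,y_2)$ be the orthonormal Jacobi coordinates in which $x_1$ joins $A$ to $B$ and $x_2$ joins $C$ to $B$. Write $\rho=|Z|$ and $|x_j|=\rho\cos\vartheta_j$, with $0\leq\vartheta_j\leq\pi/2$. There is $\gamma\in(0,\pi/2)$ such that $\vartheta_2=\gamma$ on $\{x_1=0\}$ and $\vartheta_1=\gamma$ on $\{x_2=0\}$. Since $\sin2\gamma<2\gamma<\pi$, the equation
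\begin{equation}\label{efimov}
s\cosh\frac{\pi s}2=\frac{2\sinh\gamma s}{\sin2\gamma}
\end{equation}
has a root $s>0$. For $R>e^{\pi/s}$, there is a real $f\in C_0^\infty((1,R))$ with $\int(f'^2-s^2\rho^{-2}f^2)\rho\,d\rho<0$. We set
$$
U(Z):=\rho^{-2}f(\rho)Y,\qquad Y:=\sum_{j=1,2}\frac{\sinh s\vartheta_j}{\sin2\vartheta_j}.
$$
This function is smooth outside $\{x_1=0\}\cup\{x_2=0\}$, where it satisfies
$$
\Delta U=\rho^{-2}(f''+\rho^{-1}f'+s^2\rho^{-2}f)Y .
$$
Near $x_j=0$, the function $|x_j|U$ is Lipschitz, and \eqref{efimov} says that its gradient in $x_j$ is $\cO(|x_j|)$.

Using cut-off functions equal to $1$ near the two singular sets, we write $U=U_0+\sum_jg_j/|x_j|$. Here $U_0$ is smooth and vanishes near these sets, the supports of $g_1$ and $g_2$ are disjoint, and on the support of $g_j$ the third fragment stays away from the other two. We integrate by parts, using $\Delta(g/|x|)=|x|\,{\rm div}(|x|^{-2}\nabla g)$. The boundary terms at $x_j=0$ vanish, and we get
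\begin{equation}\label{Q0}
\begin{aligned}
q_0&:=\int|\nabla U_0|^2+\sum_j\int\Big(2\nabla U_0\cdot\nabla\frac{g_j}{|x_j|}+\frac{|\nabla g_j|^2}{|x_j|^2}\Big)\\
&\phantom{:}=-\int_{x_1,x_2\neq0}U\Delta U=\|Y\|^2_{L^2(S^5)}\int\big(f'^2-s^2\rho^{-2}f^2\big)\rho\,d\rho<0 .
\end{aligned}
\end{equation}

Now let $\phi$ be the product of the three ground states. Let $\psi_j=u_j(|x_j|)\phi+v_j$ be the solution given by Proposition \ref{propcrit} for the pair $j$, multiplied by the ground state of the third fragment. For large $L$, our trial function is
$$
\Psi_L:=L^{-1}U_0(Z/L)\phi+\sum_jg_j(Z/L)\psi_j\in H^1,\qquad\|\Psi_L\|^2=\cO(L^4).
$$
Let $q$ be the form of $H(A\cup B\cup C)-\Sigma$. We claim that $L^{-2}q(\Psi_L)\to q_0$. Note that $Lu_j(L|x|)\to1/|x|$ in $L^2_{\rm loc}(\R^3)$, and in $C^1$ away from $0$.

The first term of $\Psi_L$ contributes $L^2\int|\nabla U_0|^2+\cO(L)$, because the three averaged interactions $V_1$ are integrable on $\R^3$. Consider next its cross term with $g_j(Z/L)\psi_j$. On the common support, all the fragments are at distance of order $L$ from each other. The kinetic energy gives the corresponding term of $L^2q_0$, up to $o(L^2)$. By \eqref{decayI}, the interactions give $\cO(L^{-1}\cdot L^{-2}\cdot L^{9/2}\|v_j\|)=\cO(L^{3/2})$.

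Let $I'$ be the interaction of the pair $j$ with the third fragment. Since $\psi_j$ solves the equation without $I'$,
$$
q\big(g_j(\cdot/L)\psi_j\big)=\int\big(L^{-2}|\nabla g_j|^2(Z/L)+I'g_j(Z/L)^2\big)\psi_j^2 .
$$
The first term is $L^2\int|\nabla g_j|^2|x_j|^{-2}+o(L^2)$. In the second one we expand $\psi_j^2$. By \eqref{decayI}, the part $u_j^2\phi^2$ is exponentially small, and the part $2u_j\phi v_j$ is $\cO(L^{-2}\cdot L^3\cdot L^{1/2})$. In the part $v_j^2$ we integrate first in $y_j$, on which $v_j$ does not depend. For fixed values of the other variables,
$$
L^{-2}\int I'g_j(Z/L)^2dy_j=\sum_{k,l}q_kq_l\int\frac{g_j(x_j/L,y)^2}{|c_jy+d_{kl}/L|}\,dy,
$$
where $k$ runs over the pair, $l$ runs over the third fragment, $c_j\neq0$ is a constant and $d_{kl}$ does not depend on $y$ or $L$. This expression is uniformly bounded. It tends to $0$, because $\sum q_kq_l=0$. By dominated convergence, the part $v_j^2$ is $o(L^2)$. This proves the claim.

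So $q(\Psi_L)\leq-cL^{-2}\|\Psi_L\|^2<0$ for large $L$. The functions $\Psi_L$ with $L=R^k$, $k\in\mathbb N$, have disjoint supports. The proposition follows from the min-max principle.
\end{proof}

\subsection{Choice of the masses}

We use two mechanisms. Heavy particles bind, by the Born-Oppenheimer principle. Indeed, the lowest electronic level of H$_2^+$ takes values below $-\frac12$ (see, e.g., \cite{ARV}). Using a product trial function, we can thus fix $K\geq1$ and $\delta_0>0$ such that
\begin{equation}\label{bind}
E(\cS)\leq-\tfrac12-\delta_0
\end{equation}
whenever $\cS$ consists of a negative charge of mass $1$ and two positive charges of masses at least $K$. On the other hand, light particles do not bind to an atom. Results of this kind, with much better constants, are due to Gridnev and Greiner \cite{GrGr}.

\begin{lemma}\label{lemlight}
Let $A$ be an atom with reduced mass $\nu$, and let $\cL$ be a set of at most three charges with total mass at most $\nu/1000$. Then $A$ and $\cL$ do not bind.
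\end{lemma}

\begin{proof}
Let $x$ join the two centres of mass, and let $I$ be the interaction between $A$ and $\cL$. Write $\psi=\psi_0+v$, where $\psi_0$ is the projection on the ground state of $A$. The form of $H(A\cup\cL)-E(A)-E(\cL)$ is at least
$$
\frac{500}\nu\|\nabla_x\psi\|^2+\frac{3\nu}8\|v\|^2+\la I\psi,\psi\ra .
$$
By Hardy's inequality, $\|I\psi\|\leq12\|\nabla_x\psi\|$. Therefore
$$
|\la I\psi,\psi\ra-\la I\psi_0,\psi_0\ra|\leq24\|\nabla_x\psi\|\,\|v\|\leq\frac{384}\nu\|\nabla_x\psi\|^2+\frac{3\nu}8\|v\|^2 .
$$
The mean distance between the two particles of $A$ is $3/(2\nu)$. By Newton's theorem, the mean potential of $A$ at distance $d$ from its centre of mass is at most $3/(2\nu d^2)$ in absolute value. Hardy's inequality then gives $|\la I\psi_0,\psi_0\ra|\leq18\nu^{-1}\|\nabla_x\psi\|^2$. Since $384+18<500$, the form is non-negative.
\end{proof}

The next lemma tunes one pair. It also shows that, once tuned, the small atom $A$ has almost no effect on the energies of the light particles.

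\begin{lemma}\label{lemtune}
There are $t_0,\eps_0,C_0>0$ with the following property. Let $a^+,a^-,b^-$ have masses $M\geq2K$, $1$ and $\eps\leq\eps_0$. Then there is a mass $t\in[t_0,K]$ for $b^+$ such that:
\begin{itemize}
\item[(a)] The pair $(A,B)$ is critical. Every partition of $A\cup B$ that splits $A$ or $B$ has energy at least $E(A)+E(B)+\eps/4$.
\item[(b)] Let $\cL$ be a set of at most three charges with masses at most $K\eps$, and let $\cP$ be a partition of $A\cup\{b^+\}\cup\cL$. If $\cP$ splits $A$, then $E(\cP)\geq E(A)+1/C_0$. Otherwise,
$$
E(\cP)\geq E(A)+E(\cP')-C_0\eps^{4/3},
$$
where $\cP'$ is the partition induced on $\{b^+\}\cup\cL$.
\end{itemize}
\end{lemma}

\begin{proof}
Throughout, $\eps$ is small and the constants are uniform in $M$. By Lemma \ref{lemlight}, $A$ and $B$ do not bind if $b^+$ has mass $t_0:=1/4000$. By \eqref{bind}, they bind if it has mass $K$, since $E(A)+E(B)\geq-\frac12-\frac\eps2$. Let $t<K$ be the largest mass in $[t_0,K]$ for which they do not bind.

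We prove (b). The kinetic energy of $\cL$, plus all the interactions that involve $\cL$, is bounded below by $-C\eps$. Hence a partition that splits $A$ has energy at least $e(K,1)-C\eps$. This gives the first assertion, because
\begin{equation}\label{gap}
e(K,1)-E(A)\geq e(K,1)-e(2K,1)>0 .
\end{equation}
If the part containing $A$ does not contain $b^+$, the second assertion follows from Lemma \ref{lemlight}. So it suffices to prove that, for every $\cL$ as in the statement,
\begin{equation}\label{spectator}
E(A\cup\{b^+\}\cup\cL)\geq E(A)+E(\{b^+\}\cup\cL)-C\eps^{4/3}.
\end{equation}

Let $H_3=H(A\cup\{b^+\})$, and let $E_3\leq E(A)$ be the bottom of its spectrum. Put $\xi=x_{a^-}-x_{a^+}$ and $L=\eps^{-2/3}$. We use the IMS formula for the covering $\{|\xi|\leq2L\}$, $\{|\xi|\geq L\}$. Its error is $\cO(L^{-2})=\cO(\eps^{4/3})$. In the second region, $H_3\geq e(K,1)-1/L$. By \eqref{gap}, there is therefore a real normalised state $\psi$, supported in the first region, with energy at most $E_3+C\eps^{4/3}$.

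Let $\phi_B$ be the ground state of $B$. We take $\psi\,\phi_B(x_{b^-}-x_{b^+})$ as a trial function for $A\cup B$. The cross terms in the kinetic energy vanish. The potential $\phi_B^2*|\cdot|^{-1}$ has Lipschitz constant at most $4\|\nabla\phi_B\|^2\leq4\eps^2$, so the interaction of $b^-$ with $A$ contributes at most $8\eps^2L$. Since $A$ and $B$ do not bind, we find $E(A)+E(B)\leq E_3+E(B)+C\eps^{4/3}$, that is,
\begin{equation}\label{E3}
E_3\geq E(A)-C\eps^{4/3}.
\end{equation}

We now add $\cL$, with kinetic energy $T_\cL$, and use the same covering. In the second region the total energy is at least $e(K,1)-1/L-C\eps\geq E(A)$. In the first one, the interaction of $A$ with a charge at $x$ is bounded by $2L|x-x_{a^+}|^{-1}|x-x_{a^-}|^{-1}$. By Hardy's inequality, the interaction of $A$ with $\cL$ is thus at least $-16LK\eps\,T_\cL=-16K\eps^{1/3}T_\cL$.

Let $E_\infty=\cO(\eps)$ be the ground energy of $\cL$ in the field of a fixed charge $b^+$. By scaling, the total energy in the first region is at least
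$$
E_3+(1-16K\eps^{1/3})^{-1}E_\infty\geq E_3+E_\infty-C\eps^{4/3}.
$$
In coordinates relative to $b^+$, the recoil term of $H(\{b^+\}\cup\cL)$ is at most $C\eps T_\cL$, because $t\geq t_0$. So $E(\{b^+\}\cup\cL)\leq E_\infty+C\eps^2$. With \eqref{E3}, this proves \eqref{spectator}, and (b) follows.

Finally, we take $\cL=\{b^-\}$ in (b). As $E(B)=-\eps/2+\cO(\eps^2)$, we get the inequality in (a). The pair binds when $t$ is slightly increased, so it is critical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thEf}]
We define $A$ and $B$ by Lemma \ref{lemtune}, with $M=2K$ and a small $\eps$ to be chosen. In units where $b^-$ has mass $1$, the mass of $b^+$ is $t/\eps\geq2K$. So we can apply the lemma a second time, with $B$ in the place of $A$ and $\eps_0$ in the place of $\eps$ (we may assume $\eps_0<1$). In the original units, this gives an atom $C$ where $c^-$ has mass $\eps\eps_0$ and $c^+$ has mass at most $K\eps$. The pair $(B,C)$ is critical, and every partition $\cP'$ of $B\cup C$ that splits an atom satisfies
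\begin{equation}\label{last}
E(\cP')\geq E(B)+E(C)+c\eps,
\end{equation}
with $c>0$ independent of $\eps$.

For five particles, we give $c^+$ the largest mass in $(0,K\eps]$ for which it does not bind to $B$. This mass exists and is less than $K\eps$, by Lemma \ref{lemlight} and \eqref{bind}. A partition of $B\cup\{c^+\}$ that splits $B$ has energy at least $\eps\,e(K,1)$, while $E(B)\leq\eps\,e(2K,1)$. So \eqref{last} holds again, and the pair is critical.

In both cases, $A$ and $C$ do not bind for small $\eps$, by Lemma \ref{lemlight}. We apply Lemma \ref{lemtune}(b) with $\cL=\{b^-\}\cup C$. A partition that splits $A$ has energy larger than $E(A)>\Sigma$. Any other partition that splits an atom has energy at least $\Sigma+c\eps-C_0\eps^{4/3}$, by \eqref{last}. This is larger than $\Sigma$ if $\eps$ is small enough, which proves (i). By the HVZ theorem the spectrum below $\Sigma$ is discrete, and (ii) follows from Proposition \ref{propEf}.
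\end{proof}

\end{document}
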